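\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\YY}{{\mathcal Y}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{{\mathbf d}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\wt}[1]{{\widetilde{#1}}}
\newcommand{\pv}{{\rm p.v.}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorema}{Theorem A}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Principal values of higher order Riesz transforms and rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0<n<d$ and let $N$ be odd. We show that a set $E\subset\R^d$ with $\HH^n(E)<\infty$ is $n$-rectifiable if and only if the principal values
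$$\lim_{\ve\to0}\int_{y\in E:|x-y|>\ve}\frac{P(x-y)}{|x-y|^{n+N}}\,d\HH^n(y)$$
exist almost everywhere in $E$ for all homogeneous harmonic polynomials $P$ of degree $N$. This was known for $N=1$ and for $d=2$. More generally, the rotations of any nonzero smooth odd homogeneous kernel characterize rectifiability in the same way.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq2$, $0<s<d$ and $\Omega\in C^\infty(S^{d-1})$. For a finite Borel measure $\mu$ on $\R^d$ and $\ve>0$, put
$$T^s_{\Omega,\ve}\mu(x)=\int_{|x-y|>\ve}\Omega\Bigl(\frac{x-y}{|x-y|}\Bigr)\frac{d\mu(y)}{|x-y|^s},$$
and write $\pv T^s_\Omega\mu(x)$ for the limit as $\ve\to0$, if it exists and is finite. Let $\YY_N$ be the space of real homogeneous harmonic polynomials of degree $N$, which we identify with their restrictions to the sphere. The operators $T_P^s$, $P\in\YY_N$, are the $s$-dimensional \emph{Riesz transforms of order $N$}. Those of order one have the kernels $x_i/|x|^{s+1}$.

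A set is called $n$-rectifiable if countably many $n$-dimensional Lipschitz graphs cover it up to a set of zero Hausdorff measure $\HH^n$. Our first result says that the Riesz transforms of any one odd order detect this property.

\begin{theorem}\label{teo1}
Let $0<n<d$ be integers, let $N\geq1$ be odd, and let $E\subset\R^d$ be a Borel set with $\HH^n(E)<\infty$. Then $E$ is $n$-rectifiable if and only if, for every $P\in\YY_N$, $\pv T^n_P(\HH^n_{|E})(x)$ exists for $\HH^n$-almost every $x\in E$.
\end{theorem}

On rectifiable sets, principal values exist almost everywhere for every smooth odd kernel (see \cite{Mas} and \cite[Chapter 20]{Mattila-book}), so the issue is the converse. For $N=1$ it was proved by Mattila \cite{Mattila} and by Mattila and Preiss \cite{MP} for sets of positive lower density, and by Tolsa \cite{Tolsa-pv} in general. For $N\geq3$ the problem goes back to Huovinen \cite{Huovinen}, who treated the planar kernels $z^N/|z|^{N+1}$ on sets of positive lower density. Jaye and Merch\'an \cite{JM} removed the density assumption, again in the plane. See \cite{Villa} for other planar kernels. To the best of our knowledge, Theorem \ref{teo1} was open whenever $d\geq3$ and $N\geq3$.

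There is an essential difference between $N=1$ and $N\geq3$. For $N=1$ the $L^2$ boundedness of the operator already forces rectifiability in codimension one \cite{NTV}, and for Ahlfors--David regular sets the same has recently been announced in all codimensions \cite{OpenAI}. For $N\geq3$ this is false. Jaye and Nazarov \cite{JN} in the plane, and Mateu and Prat \cite{MaPr} in $\R^d$, constructed purely unrectifiable measures of codimension one for which Riesz transforms of higher odd order are bounded in $L^2$. So Theorem \ref{teo1} cannot be deduced from a theorem of David--Semmes type: the convergence of the truncated integrals has to be used.

Denote by $\Theta_\mu^{s,*}(x)=\limsup_{r\to0}r^{-s}\mu(B(x,r))$ the upper density of $\mu$. For $N\geq3$, Theorem \ref{teo1} follows from the next result, in which $\Omega$ need not be a polynomial or odd, and $s$ need not be an integer.

\begin{theorem}\label{teo2}
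Let $0<s<d$, and suppose that $\Omega\in C^\infty(S^{d-1})$ is not the restriction of a linear function. Let $\mu$ be a finite Borel measure on $\R^d$ and $E$ a Borel set such that $\mu(E)>0$ and
$$0<\Theta_\mu^{s,*}(x)<\infty\qquad\mbox{for all }x\in E.$$
Assume that for every $O\in SO(d)$, $\pv T^s_{\Omega\circ O}\mu$ exists $\mu$-almost everywhere in $E$. Then $\Omega$ is odd, $s$ is an integer, and $E$ is $s$-rectifiable.
\end{theorem}

The case of a nonzero linear $\Omega$ is the subject of \cite{Tolsa-pv} and, for non-integer $s$, of \cite{RT}. Together with \cite{Tolsa-pv}, Theorem \ref{teo2} settles the problem for all rotation invariant families of smooth odd homogeneous kernels:

\begin{coro}
Let $\Omega\in C^\infty(S^{d-1})$ be odd and not identically zero, let $0<n<d$ be an integer, and let $E$ be a Borel set with $\HH^n(E)<\infty$. Then $E$ is $n$-rectifiable if and only if, for every $O\in SO(d)$, $\pv T^n_{\Omega\circ O}(\HH^n_{|E})$ exists $\HH^n$-almost everywhere in $E$.
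\end{coro}

The rotations cannot be omitted, by an example of Huovinen \cite{Huovinen2}.

The strategy of the proof is Tolsa's \cite{Tolsa-pv}. A Taylor expansion of a smoothed transform at a much larger scale shows that the measure stays flat. A stopping time argument in the manner of L\'eger \cite{Leger} then gives an approximating Lipschitz graph. Finally, a Fourier lower bound for the $L^2$ norm of the transform on this graph shows that few points stop.

For $N=1$ the Taylor expansion produces flatness from nothing, because a certain trace is positive. For $N\geq3$ we do not have this positivity, and we use the expansion only to propagate flatness. The first flat scale comes from the following result. For a Radon measure $\nu$, let $Z_N(\nu)$ be the set of points $x\in\R^d$ such that
$$\int_{B(x,r)}P(x-y)\,d\nu(y)=0\qquad\mbox{for all $r>0$ and all $P\in\YY_N$}.$$
We call $\nu$ \emph{$N$-symmetric} if $\supp\nu\subset Z_N(\nu)$. We say that $\nu$ has \emph{$s$-growth} if $\sup_{x,r}r^{-s}\nu(B(x,r))<\infty$.

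\begin{theorem}\label{teosym}
Let $N\geq2$ and $0<s<d$, and let $\nu\neq0$ be an $N$-symmetric measure with $s$-growth. Then $N$ is odd, $s$ is an integer, and there are an $s$-plane $L$ and $c>0$ such that $\nu=c\,\HH^s_{|L}$ in a neighborhood of some point of $L$.
\end{theorem}

As in \cite{MP}, \cite{Huovinen} and \cite{KP}, the starting point is that the support lies in a real analytic variety. What allows us to work in all dimensions is that the values and the first normal derivatives of a harmonic polynomial along a proper subspace can be prescribed freely. We use this to prove Theorem \ref{teosym}, and again to show that near any $n$-plane the transforms of order $N$ reproduce those of order one up to a quadratic error. Unlike in \cite{Tolsa-pv}, we use both the tangential and the normal components, so that one $L^2$ estimate controls the density and the slope together. No $Tb$ theorem is needed.

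Section \ref{secprelim} contains notation and known facts, and Section \ref{secfourier} the $L^2$ estimate. Symmetric measures are studied in Section \ref{secsym}. In Section \ref{secmain} we reduce Theorem \ref{teo2} to a Main Lemma, which is proved in Sections \ref{secgraph} and \ref{secstop}.

\section{Preliminaries}\label{secprelim}

\subsection{Notation}
We write $a\lesssim b$ if $a\leq Cb$. Unless the context indicates otherwise, $C$ depends only on $d$, $s$ and $N$. Balls are open, and $B_n(p,r)$ is a ball of $\R^n$. We identify $\R^n$ with $\R^n\times\{0\}\subset\R^d$, denote by $\Pi$ the orthogonal projection onto it, and write $z^\top=\Pi z$, $z^\bot=z-\Pi z$. The measure $\HH^n$ is normalized so that $\sigma:=\HH^n_{|\R^n}$ is Lebesgue measure on $\R^n$. We set
$$\mu_{x,r}(U)=r^{-s}\mu(x+rU)$$
and
$$\dd(\nu,\nu')=\sup\Bigl\{\Bigl|\int f\,d(\nu-\nu')\Bigr|:\ \Lip f\leq1,\ \supp f\subset\overline B(0,1)\Bigr\}.$$
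The quantity $\dd$ is continuous under weak convergence.

Fix a smooth radial non-increasing function $\chi$ which equals $1$ on $B(0,1/2)$ and is supported in $B(0,1)$. If $K$ is a kernel homogeneous of degree $-s$ and $0<a\leq b$, put
$$K_{a,b}(z)=K(z)\bigl(\chi(z/b)-\chi(z/a)\bigr).$$
The last factor is an average of the characteristic functions of the annuli $\{ta<|z|\leq tb\}$, $1/2\leq t\leq1$.

\subsection{Harmonic polynomials}
The spaces $\YY_N$ are irreducible and pairwise inequivalent representations of $SO(d)$. Hence the projection of $\Omega$ onto $\YY_N$ is an integral of the functions $\Omega\circ O$ against a smooth function of $O$. If this projection is not zero, then $\YY_N$ lies in the $C^\infty$ closure of the span of the functions $\Omega\circ O$, where $O$ runs over any dense subset of $SO(d)$.

\begin{lemma}\label{lemext}
Let $V\subset\R^d$ be a subspace of codimension $k$, $1\leq k\leq d-1$. Write $z=z'+z''$ with $z'\in V$, $z''\in V^\bot$. Let $p$ be a homogeneous polynomial on $V$. There are constants $a_i,b_i$ depending only on $i$ and $k$, with $a_0=b_0=1$, such that:
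\begin{itemize}
\item[(a)] if $p$ has degree $N$, then $\sum_{i\geq0}a_i|z''|^{2i}(\Delta^ip)(z')\in\YY_N$;
\item[(b)] if $p$ has degree $N-1$ and $e\in V^\bot$, then $(e\cdot z)\sum_{i\geq0}b_i|z''|^{2i}(\Delta^ip)(z')\in\YY_N$.
\end{itemize}
\end{lemma}

\begin{proof}
The Laplacians vanish if $2i(2i+k-2)a_i=-a_{i-1}$ and $2i(2i+k)b_i=-b_{i-1}$.
\end{proof}

Let $N$ be odd and $V=\R^n$. For $i\leq n$ let $P_i$ be given by (a) with $p=z_i|z|^{N-1}$. For $i>n$ let $P_i$ be given by (b) with $p=|z|^{N-1}$ and $e=e_i$. Put
$$\mathbf P=(P_1,\ldots,P_d),\qquad K^N(z)=\frac{\mathbf P(z)}{|z|^{n+N}}.$$
Then $\mathbf P(z)=z|z^\top|^{N-1}+O(|z^\bot|^2|z|^{N-2})$, and so
\begin{equation}\label{eqsecond}
K^N(z)-\frac{z}{|z^\top|^{n+1}}\quad\mbox{vanishes to second order on }\R^n\setminus\{0\}.
\end{equation}

\subsection{Singular integrals on Lipschitz graphs}
In the following theorem, the $L^2$ bound can be found in \cite{David} or \cite{Tolsa-plms}. The rest follows from it by Calder\'on--Zygmund theory \cite[Chapter 2]{Tolsa-book}.

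\begin{theorema}
There is an integer $m=m(d)\geq1$ with the following property. Let $K$ be odd, smooth on $\R^d\setminus\{0\}$ and homogeneous of degree $-n$. Set $\|K\|=\|K\|_{C^m(S^{d-1})}$ and
$$T_*\lambda(x)=\sup_{\ve>0}\Bigl|\int_{|x-y|>\ve}K(x-y)\,d\lambda(y)\Bigr|.$$
Let $\Gamma$ be the graph of a $1$-Lipschitz map $\R^n\to\R^{d-n}$. Then
$$\|T_*(f\HH^n_{|\Gamma})\|_{L^q(\Gamma)}\leq C_q\|K\|\,\|f\|_{L^q(\Gamma)},\qquad 1<q<\infty,$$
and for every finite signed measure $\lambda$ on $\R^d$ and $t>0$,
$$\HH^n\{x\in\Gamma:T_*\lambda(x)>t\}\leq C\|K\|\,\|\lambda\|/t.$$
\end{theorema}

\section{The $L^2$ estimate on Lipschitz graphs}\label{secfourier}

In the next lemma $A$, $\rho$ and $\ell$ depend on an index $j$, which we omit. All limits are taken as $j\to\infty$. Later on it will be essential that the exponent of $\alpha$ in the conclusion is larger than $2$.

\begin{lemma}\label{lemfourier}
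Let $N$ be odd and $0<\alpha\leq1/2$. Let $K$ be an $\R^d$-valued kernel as in Theorem A with $\|K-K^N\|\leq\alpha^2$. For each $j$, let $A:\R^n\to\R^{d-n}$ be $\alpha$-Lipschitz and let $\rho:B_n(0,7)\to[1-\alpha,1+\alpha]$, both smooth on $B_n(0,7)$. Let $\ell:B_n(0,3)\to(0,1)$ be continuous. Put $\wt A(p)=(p,A(p))$ and $\nu=\wt A_\#(\rho\,dp)$. Suppose that:
\begin{itemize}
\item[(a)] on $B_n(0,5)$, $A\to0$ uniformly and $\rho\to1$ weakly in $L^2$;
\item[(b)] $\ell(p)\sup_{B_n(p,\ell(p))}(|\nabla\rho|+|\nabla^2A|)\to0$ uniformly in $p\in B_n(0,3)$;
\item[(c)] the function $p\mapsto K_{\ell(p),1}*\nu(\wt A(p))$ tends to $0$ in measure on $B_n(0,3)$.
\end{itemize}
Then
$$\limsup\int_{B_n(0,2)}\bigl(|\rho-1|+|\nabla A|\bigr)^2\,dp\lesssim\alpha^4.$$
\end{lemma}

\begin{proof}
By Theorem A the functions in (c) are bounded in $L^4$, so they tend to $0$ in $L^2(B_n(0,3))$.

We first discard the nonlinear terms. Put $w_p(u)=\chi(u)-\chi(u/\ell(p))$. Let $H$ be odd, homogeneous of degree $-n$ and smooth on the cone $\{z\neq0:|z^\bot|\leq2|z^\top|\}$, and let $\|H\|'$ be its $C^m$ norm on the part of the unit sphere in this cone. Then
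\begin{equation}\label{eqH}
\Bigl\|\int H\Bigl(p-q,\frac{A(p)-A(q)}\alpha\Bigr)w_p(p-q)f(q)\,dq\Bigr\|_{L^2(B_n(0,3))}\lesssim\|H\|'\,\|f\|_\infty .
\end{equation}
To see this, multiply $H$ by an even homogeneous cutoff equal to $1$ for $|z^\bot|\leq|z^\top|$ and apply Theorem A on the graph of $A/\alpha$. Truncating according to $|z^\top|$ rather than $|z|$ changes the integral by at most $C\|H\|'\|f\|_\infty$.

If $z=\wt A(p)-\wt A(q)$, then $\bigl||z|-|p-q|\bigr|\leq\alpha^2|p-q|$. So replacing $w_p(z)$ by $w_p(p-q)$ in the integral $K_{\ell(p),1}*\nu(\wt A(p))$ changes it by $O(\alpha^2)$. Next apply \eqref{eqH} with $f=\rho$ and
$$H(z)=K(z^\top,\alpha z^\bot)-\frac{(z^\top,\alpha z^\bot)}{|z^\top|^{n+1}}.$$
Here $\|H\|'\lesssim\alpha^2$, by \eqref{eqsecond} and the assumption on $K$. Apply \eqref{eqH} also with $f=\rho-1$ and $H(z)=\alpha z^\bot/|z^\top|^{n+1}$. It follows that, up to an error whose $L^2$ norm is $O(\alpha^2)$, the tangential and normal parts of $K_{\ell(p),1}*\nu(\wt A(p))$ are
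$$\int\frac{p-q}{|p-q|^{n+1}}\,w_p(p-q)(\rho(q)-1)\,dq\quad\mbox{and}\quad\int\frac{A(p)-A(q)}{|p-q|^{n+1}}\,w_p(p-q)\,dq.$$
By Taylor's formula, oddness and (b), these integrals change by $o(1)$ if $w_p$ is replaced by $\chi$ and principal values are taken. Thus, with
$$Rf(p)=\pv\!\!\int\frac{p-q}{|p-q|^{n+1}}\chi(p-q)f(q)\,dq,\quad
\Lambda f(p)=\pv\!\!\int\frac{f(p)-f(q)}{|p-q|^{n+1}}\chi(p-q)\,dq,$$
we have
\begin{equation}\label{eqlin}
\|R(\rho-1)\|_{L^2(B_n(0,3))}+\|\Lambda A\|_{L^2(B_n(0,3))}\lesssim\alpha^2+o(1).
\end{equation}

The Fourier multiplier of $R$ is asymptotic to a nonzero multiple of $\xi/|\xi|$ as $|\xi|\to\infty$. That of $\Lambda$ is
$$\int\frac{1-\cos(u\cdot\xi)}{|u|^{n+1}}\,\chi(u)\,du=c|\xi|+O(1),\qquad c>0.$$
By Plancherel's theorem,
$$\|g\|_2\lesssim\|Rg\|_2+\|g\|_{H^{-1}},\qquad\|\nabla g\|_2\lesssim\|\Lambda g\|_2+\|g\|_2.$$
Take $\zeta\in C_c^\infty(B_n(0,3))$ equal to $1$ on $B_n(0,2)$, and use these inequalities for $g=\zeta(\rho-1)$ and $g=\zeta A$ respectively. The commutator $[R,\zeta]$ has a kernel supported in $B_n(0,4)^2$ and bounded by $C|p-q|^{1-n}$, so it is compact on $L^2$. By (a), $\|[R,\zeta](\rho-1)\|_2\to0$, and also $\|\zeta(\rho-1)\|_{H^{-1}}\to0$. The commutator $[\Lambda,\zeta]$ is the sum of $\nabla\zeta\cdot R$ and an operator with a kernel of the same weakly singular type. Hence $\|[\Lambda,\zeta]A\|_2\lesssim\|A\|_{L^2(B_n(0,4))}\to0$. The lemma now follows from \eqref{eqlin}.
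\end{proof}

\section{Flatness of symmetric measures}\label{secsym}

In this section $\nu$ is a nonzero measure with $s$-growth, and $Z=Z_N(\nu)$. A point $x$ belongs to $Z$ exactly when, for every $P\in\YY_N$, the image of $P(x-y)\,d\nu(y)$ under $y\mapsto|x-y|$ is the zero measure. So for $x\in Z$ the integral of $P(x-y)$ against any rapidly decreasing radial weight vanishes. By uniqueness for the Laplace transform, $Z$ is the common zero set of the real analytic functions
\begin{equation}\label{eqgauss}
x\mapsto\int P(x-y)\,e^{-t|x-y|^2}\,d\nu(y),\qquad P\in\YY_N,\ t>0.
\end{equation}

\begin{lemma}\label{lemconst}
Let $N$ be odd, and let $\Sigma\subset Z$ be a connected smooth embedded submanifold of dimension $k$, $1\leq k\leq d-1$. Then $\nu_{|\Sigma}=c\,\HH^k_{|\Sigma}$ for some $c\geq0$.
\end{lemma}

\begin{proof}
Let $\phi$ be a smooth tangent vector field with compact support in $\Sigma$. Constants may depend on $\Sigma$ and $\phi$. For $x\in\Sigma$, let $P_x\in\YY_N$ be given by Lemma \ref{lemext}(a) with $V=T_x\Sigma$ and $p(z)=(\phi(x)\cdot z)|z|^{N-1}$. Then $P_x(z)$ is the product of $\phi(x)\cdot z$ and a fixed polynomial in $|z'|^2$ and $|z''|^2$. In particular it is odd in $z'$ and smooth in $x$. Put
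$$J_r(y)=\frac1{r^{k+N+1}}\int_\Sigma P_x(x-y)\,\chi\Bigl(\frac{x-y}r\Bigr)\,d\HH^k(x).$$
Since $\Sigma\subset Z$, Fubini's theorem gives $\int J_r\,d\nu=0$.

The function $J_r$ vanishes outside the $r$-neighborhood of $\supp\phi$. Let $y$ be in this neighborhood, with $r$ small, and let $x_0$ be the point of $\Sigma$ nearest to $y$. Near $x_0$ write $\Sigma$ as a graph $x=x_0+v+w(v)$ over its tangent plane. Here $w(v)=O(|v|^2)$ is normal and the Jacobian is $1+O(|v|^2)$. The integrand equals
$$P_{x_0}(v+x_0-y)\,\chi\bigl((v+x_0-y)/r\bigr)+O(r^{N+1})$$
and vanishes for $|v|>r$. The first term is odd in $v$, because $x_0-y$ is normal to $\Sigma$ at $x_0$. Hence $|J_r(y)|\leq C$.

If $y\notin\Sigma$, then $J_r(y)=0$ for small $r$. If $y\in\Sigma$, then $x_0=y$, and the component of $x-y$ normal to $T_x\Sigma$ is $O(|v|^2)$. Since $|x-y|=|v|+O(|v|^3)$, we get
$$P_x(x-y)=\bigl(\phi(y)\cdot v+D_v\phi(y)\cdot v\bigr)|v|^{N-1}+O(|v|^{N+2}).$$
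Therefore $J_r(y)\to c_0\dv_\Sigma\phi(y)$ as $r\to0$, where $c_0=k^{-1}\int_{\R^k}|v|^{N+1}\chi(v)\,dv>0$. By dominated convergence, $\int_\Sigma\dv_\Sigma\phi\,d\nu=0$. As $\phi$ is arbitrary and $\Sigma$ is connected, the lemma follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{teosym}]
Let $k$ be the least integer for which there are an open set $U$ meeting $\supp\nu$ and a $k$-dimensional real analytic submanifold $\Sigma\subset U$ containing $U\cap\supp\nu$. We allow $k=d$. Since $\nu$ has no atoms, $k\geq1$. Shrinking $U$, we may assume that $\Sigma$ is connected and covered by one chart.

We claim that $\Sigma\subset Z$. Otherwise one of the functions \eqref{eqgauss} restricts to an analytic function $\Phi\not\equiv0$ on $\Sigma$ which vanishes on $U\cap\supp\nu$. Take a partial derivative of $\Phi$ of least order which does not vanish identically on $U\cap\supp\nu$. Then some derivative of one order less vanishes on that set and has nonzero gradient at one of its points. Near that point, $\supp\nu$ lies in an analytic submanifold of dimension $k-1$, against the choice of $k$.

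Suppose that $k=d$. Then the functions \eqref{eqgauss} vanish identically. The Fourier transform of $P(x)e^{-|x|^2}$ is $P(\xi)$ times a Gaussian, and the polynomials in $\YY_N$ have no common zero other than the origin. So $\widehat\nu$ is supported at the origin and $\nu$ has a polynomial density. This is incompatible with $s$-growth, since $s<d$. Thus $k\leq d-1$.

Suppose that $N$ is even. Take $x\in U\cap\supp\nu$, and let $P$ be given by Lemma \ref{lemext}(a) with $V=T_x\Sigma$ and $p=|z|^N$. Then $P(x-y)>0$ for all $y\in\Sigma\setminus\{x\}$ close to $x$, which contradicts $x\in Z$. So $N$ is odd and $N\geq3$. By Lemma \ref{lemconst}, $\nu=c\,\HH^k_{|\Sigma}$ in $U$, with $c>0$.

Now let $x\in\Sigma$, let $e$ be normal to $\Sigma$ at $x$, and write $\Sigma$ near $x$ as a graph $y=x+v+w(v)$. Then $e\cdot w(v)=q(v)+O(|v|^3)$ for a quadratic form $q$ on $T_x\Sigma$. Let $P$ be given by Lemma \ref{lemext}(b) with $p(v)=q(v)|v|^{N-3}$. As $r\to0$,
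$$0=\int P(y-x)\chi\Bigl(\frac{y-x}r\Bigr)d\nu(y)=c\,r^{k+N+1}\int_{T_x\Sigma} q(v)^2|v|^{N-3}\chi(v)\,dv+O(r^{k+N+2}).$$
Hence $q=0$. So the second fundamental form of $\Sigma$ vanishes, and $\Sigma$ is an open subset of a $k$-plane $L$.

By analyticity $L\subset Z$. Lemma \ref{lemconst}, applied to $L$, shows that $\nu_{|L}=c\,\HH^k_{|L}$ on the whole plane. The growth condition gives $k\geq s$ on small balls and $k\leq s$ on large balls.
\end{proof}

The next lemma says that a symmetric measure which is nearly flat at infinity is flat. Statements of this type originate in \cite{Preiss}. The proof is the large scale Taylor expansion of \cite[Section 8]{Tolsa-pv}.

\begin{lemma}\label{lemrigid}
Let $N\geq3$ be odd and let $s=n$ be an integer. There is $\tau_0>0$, depending only on $d,n,N$, with the following property. If $\nu$ is $N$-symmetric, has $n$-growth, and $\dd(\nu_{0,R},\sigma)\leq\tau_0$ for all $R>1$, then $\nu=c\,\HH^n_{|L}$ and $Z_N(\nu)=L$ for some $n$-plane $L$ and $c>0$. In particular, $Z_N(\sigma)=\R^n$.
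\end{lemma}

\begin{proof}
If $\tau_0$ is small, then $\nu\neq0$. Put $\kappa(z)=\mathbf P(z)^\bot\chi(z)$. The function
$$\Phi_R(x)=R^{-n}\int\kappa\bigl((x-y)/R\bigr)\,d\nu(y)$$
vanishes on $Z$, and its second derivatives are $O(R^{-2})$ by the growth condition. So for fixed $x,x'\in Z$,
$$M_R(x-x')=O(1/R),\qquad\mbox{where }M_R=\int D\kappa(-y)\,d\nu_{0,R}(y).$$
For $z\in\R^n$, $D\kappa(z)$ is the map $v\mapsto|z|^{N-1}\chi(z)\,v^\bot$. Hence $M_R$ is within $C\tau_0$ of a fixed positive multiple of the map $v\mapsto v^\bot$. If $\tau_0$ is small, a subsequential limit of $M_R$ as $R\to\infty$ has rank $d-n$, and its kernel contains $Z-Z$. Thus $Z$ lies in an $n$-plane $L$.

By Theorem \ref{teosym}, $\supp\nu$ contains an open subset of $L$. So $Z=L$ by analyticity, and Lemma \ref{lemconst} completes the proof.
\end{proof}

\section{The Main Lemma and the proof of Theorem \ref{teo2}}\label{secmain}

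Let $\VV$ be a linear subspace of $C^\infty(S^{d-1})$, with closure $\overline\VV$. We will work with compact sets $G\subset F$ such that:
\begin{itemize}
\item[(i)] $\mu(B(x,r))\leq Mr^s$ for all $x\in F$ and $r>0$;
\item[(ii)] for each $\Omega'\in\VV$, $T^s_{\Omega',\ve}\mu$ converges uniformly on $F$ as $\ve\to0$;
\item[(iii)] $r^{-s}\mu(B(x,r)\setminus F)\to0$ as $r\to0$, uniformly for $x\in G$.
\end{itemize}

\begin{lemma}\label{lemblow}
Assume (i)--(iii). Let $x_j\in G$ and $r_j\to0$. Along a subsequence, $\mu_{x_j,r_j}$ and $(\mu_{|F})_{x_j,r_j}$ converge weakly to the same measure $\nu$, which has $s$-growth. If $\YY_N\subset\overline\VV$, then every limit of points $z_j\in r_j^{-1}(F-x_j)$ belongs to $Z_N(\nu)$, and $\nu$ is $N$-symmetric.
\end{lemma}

\begin{proof}
The convergence follows from (i) and (iii). Consequently each point of $\supp\nu$ is a limit of points $z_j$ as in the statement, and (i) gives the growth of $\nu$.

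Let $z_j\to z$, $\Omega'\in\VV$ and $g\in C_c^\infty(0,\infty)$. Writing $g$ as a superposition of characteristic functions of intervals, we get from (ii)
$$\int\Omega'\Bigl(\frac{z_j-y}{|z_j-y|}\Bigr)\frac{g(|z_j-y|)}{|z_j-y|^s}\,d\mu_{x_j,r_j}(y)\to0.$$
So the same integral, with $z$ and $\nu$ in place of $z_j$ and $\mu_{x_j,r_j}$, is zero. This identity extends to $\Omega'\in\overline\VV$. Since $g$ is arbitrary and $\nu$ has no atoms, $z\in Z_N(\nu)$.
\end{proof}

\begin{mlemma}\label{mlem}
Let $s=n$ be an integer and assume (i)--(iii). Suppose that $\VV$ consists of odd functions and that $\YY_N\subset\overline\VV$ for some odd $N\geq3$. Suppose also that there are $y_j\in G$ and $t_j\to0$ such that
$$\mu_{y_j,t_j}\to\sigma\ \mbox{ weakly}\qquad\mbox{and}\qquad t_j^{-n}\mu(B(y_j,10t_j)\setminus G)\to0.$$
Then there is an $n$-dimensional Lipschitz graph $\Gamma$ with $\mu(\Gamma\cap G)>0$.
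\end{mlemma}

\begin{proof}[\bf Proof of Theorem \ref{teo2}, assuming Main Lemma \ref{mlem}]
Let $\VV$ be the span of the functions $\Omega\circ O$, with $O$ in a countable dense subset of $SO(d)$. Let $E'\subset E$ be a Borel set of positive measure. By Egorov's theorem and the density theorem, there are compact sets $G\subset F\subset E'$ satisfying (i)--(iii), with $\mu(G)>0$.

Take a $\mu$-density point $x_0\in G$ of $G$, and radii $r_j\to0$ such that $r_j^{-s}\mu(B(x_0,r_j))$ is bounded below by a positive constant. Along a subsequence, $\mu_{x_0,r_j}$ and $(\mu_{|G})_{x_0,r_j}$ converge to a measure $\nu\neq0$ with $s$-growth. By Lemma \ref{lemblow}, $\nu$ is $N$-symmetric for every $N$ such that the projection of $\Omega$ onto $\YY_N$ is not zero. No nonzero measure is $0$-symmetric, so by Theorem \ref{teosym} all such $N$ are odd. Hence $\Omega$ is odd. Since $\Omega$ is not linear, one of these $N$ is at least $3$. By Theorem \ref{teosym} again, $s=n$ is an integer and $\nu=c\,\HH^n_{|L}$ near some point $z$ of an $n$-plane $L$.

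After rotating the coordinates and multiplying $\mu$ by a constant, we may assume that $L=z+\R^n$ and $c=1$. Choose $y_j\in G$ with $(y_j-x_0)/r_j\to z$. For fixed $\lambda>0$ we have $\mu_{y_j,\lambda r_j}\to\nu_{z,\lambda}$, and $\nu_{z,\lambda}\to\sigma$ as $\lambda\to0$. So the hypotheses of the Main Lemma hold with $t_j=\lambda_jr_j$, if $\lambda_j\to0$ slowly enough.

Thus every subset of $E$ of positive measure meets a Lipschitz graph in positive measure. By exhaustion, countably many such graphs cover $\mu$-almost all of $E$. Since $\Theta^{n,*}_\mu>0$ on $E$, the remaining set is also $\HH^n$-null \cite[Theorem 6.9]{Mattila-book}.
\end{proof}

\section{Construction of the approximating graph}\label{secgraph}

From now on we assume the hypotheses of the Main Lemma. For each $j$ we replace $\mu$, $F$, $G$ by $\mu_{y_j,t_j}$, $t_j^{-1}(F-y_j)$, $t_j^{-1}(G-y_j)$, and we omit $j$ from the notation. We always take $j$ large. The symbol $o(1)$ stands for a quantity that tends to $0$ as $j\to\infty$, uniformly in the points and radii involved. Its rate may depend on $M$ and on the parameter $\tau$ below, but the constants $C$ do not. Note that Lemma \ref{lemblow} now applies to any points $x_j\in G$ and any \emph{bounded} radii $r_j>0$.

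\subsection{The stopping time}
Put
$$F'=F\cap B(0,50),\qquad\mu'=\mu_{|F'},\qquad S=G\cap B(0,10).$$
By Lemma \ref{lemblow} and the identity $Z_N(\sigma)=\R^n$,
\begin{equation}\label{eqnear}
\sup_{y\in F'}|y^\bot|=o(1).
\end{equation}
Let $0<\tau\leq\tau_0$ be a small constant, depending only on $d,n,N$, to be fixed at the end. For $x\in S$ define
$$h(x)=\sup\{r\in(0,1]:\dd(\mu_{x,r},\sigma)\geq\tau\},$$
with $h(x)=0$ if there is no such $r$. Since $\dd(\mu_{x,r},\sigma)$ is continuous in $(x,r)$, the function $h$ is Borel, and the supremum is attained when $h(x)>0$. From \eqref{eqnear} and $\mu\to\sigma$ we get $\sup_Sh=o(1)$.

For $\rho>0$ and an affine map $A:\R^n\to\R^{d-n}$, let $\sigma_{\rho,A}$ be the image of $\rho\,dp$ under $p\mapsto(p,Ap)$.

\begin{lemma}\label{lemactive}
Let $x_j\in S$ and $r_j>0$, with $h(x_j)\leq r_j\leq60$. Along a subsequence, $\mu_{x_j,r_j}$ and $(\mu_{|F})_{x_j,r_j}$ converge to $\sigma_{\rho,A}$, where $A$ is linear and
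$$|\rho-1|+|\nabla A|\leq C_1\tau.$$
Every limit of points of $r_j^{-1}(F-x_j)$ lies on the graph of $A$.
\end{lemma}

\begin{proof}
Let $\nu$ be the limit given by Lemma \ref{lemblow}. We may assume that $r_j$ converges. If its limit is positive, then $\nu=\sigma$ by \eqref{eqnear}. If $r_j\to0$, then $\dd(\nu_{0,R},\sigma)\leq\tau$ for all $R>1$, by the definition of $h$. In both cases Lemma \ref{lemrigid} gives $\nu=c\,\HH^n_{|L}$ and $Z_N(\nu)=L$. So $L$ contains all the limit points in the statement, and in particular the origin. Thus $\nu$ is dilation invariant and $\dd(\nu,\sigma)\leq\tau$.

Testing with $\dist(y,L)(1-|y|)_+$ shows that $L$ is the graph of a linear map of norm at most $C\tau$. Testing with $(1-|y|)_+$ gives $|c-1|\lesssim\tau$.
\end{proof}

We require $\alpha:=2C_1\tau\leq1/2$. Arguing by contradiction, and using Lemma \ref{lemactive} with radius $|y-x|$ when $|y-x|>h(x)$, we obtain for large $j$
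\begin{equation}\label{eqcone}
|y-x|\leq2|\Pi y-\Pi x|+h(x)\qquad\mbox{for all }x\in S,\ y\in F'.
\end{equation}
In particular, $\{x\in S:h(x)=0\}$ lies on a Lipschitz graph. It remains to show that this set has positive measure.

Choose $\delta=\delta_j>0$ so that $\delta=o(1)$ and $\mu\{x\in S:0<h(x)<\delta\}=o(1)$. For $p\in\R^n$ put
$$\ell(p)=\delta+\frac1{10}\inf_{x\in S}\bigl(|p-\Pi x|+h(x)\bigr).$$
This function is positive and $\frac1{10}$-Lipschitz. Since $\mu_{|G}\to\sigma$ in $B(0,10)$, we have $\sup_{B_n(0,9)}\ell=o(1)$. Write $Q(p,r)$ for the cylinder $\Pi^{-1}(B_n(p,r))$.

\begin{lemma}\label{lemcyl}
There is $\ve=o(1)$ with the following property. For all $p\in B_n(0,8)$ and $\ell(p)\leq r\leq1$ there are a number $\rho_{p,r}$ and an affine map $A_{p,r}$, with $|\rho_{p,r}-1|+|\nabla A_{p,r}|\leq C_1\tau$, such that:
\begin{itemize}
\item[(a)] $\bigl|\int f\,d(\mu'-\sigma_{\rho_{p,r},A_{p,r}})\bigr|\leq\ve r^n(\|f\|_\infty+r\Lip f)$ whenever $f$ vanishes outside $Q(p,r)$;
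\item[(b)] every point of $F'\cap Q(p,r)$ is within $\ve r$ of the graph of $A_{p,r}$, and every point of this graph in $Q(p,r)$ is within $\ve r$ of $F'$.
\end{itemize}
\end{lemma}

\begin{proof}
Otherwise there are $\ve_0>0$ and a sequence of triples $(j,p,r)$, with $j\to\infty$, for which the conclusion fails with $\ve=\ve_0$. Choose $x\in S$ with $|p-\Pi x|+h(x)\leq10r$. By \eqref{eqcone}, $F'\cap Q(p,r)\subset B(x,25r)$. Also, $F'$ coincides with $F$ in $B(x,30r)$.

Apply Lemma \ref{lemactive} with center $x$ and radius $10r$, and scale the limit measure back. Its part in $Q(p,r)$ is contained in $B(x,25r)$ as well. Weak convergence is uniform on bounded equi-Lipschitz families of functions supported in a fixed ball, so (a) holds for large $j$. Part (b) holds too: all limit points of the rescaled sets $F$ lie on the limit plane, and every point of that plane is in the support of the limit of the rescaled measures $\mu_{|F}$. This is a contradiction.
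\end{proof}

\subsection{The graph and its density}
Take a Whitney partition of unity for $\ell$. That is, take a finite family of balls $B_i=B_n(p_i,\ell_i)$ with bounded overlap, where $p_i\in B_n(0,8)$ and $\ell_i=\ell(p_i)$, and functions $0\leq\vphi_i\in C_c^\infty(B_i)$ such that $\sum_i\vphi_i=1$ on $B_n(0,7)$ and $|\nabla^k\vphi_i|\lesssim\ell_i^{-k}$ for $k\leq2$. Put $\rho_i=\rho_{p_i,\ell_i}$ and $A_i=A_{p_i,\ell_i}$. On $B_n(0,7)$ define
$$\rho=\sum_i\vphi_i\rho_i,\qquad A=\sum_i\vphi_iA_i.$$

If $B_k$ meets $B_i$, then $\ell_k\approx\ell_i$ and both balls lie in $B_n(p_i,4\ell_i)$. Compare $(\rho_i,A_i)$ and $(\rho_k,A_k)$ with the pair given by Lemma \ref{lemcyl} for this larger ball, using (a) with functions of $\Pi y$ for the densities and (b) for the affine maps. We get, on $B_i$,
$$|\rho_i-\rho_k|+|\nabla A_i-\nabla A_k|+\ell_i^{-1}|A_i-A_k|\lesssim\ve.$$
Consequently, on $B_i\cap B_n(0,7)$,
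\begin{equation}\label{eqwhit}
|\rho-\rho_i|+\ell_i|\nabla\rho|+\ell_i^{-1}|A-A_i|+|\nabla A-\nabla A_i|+\ell_i|\nabla^2A|\lesssim\ve.
\end{equation}
Hence $|\rho-1|+|\nabla A|\leq\alpha$ on $B_n(0,7)$. Extend $A$ to an $\alpha$-Lipschitz map on $\R^n$, and define $\wt A$ and $\nu$ as in Lemma \ref{lemfourier}. By \eqref{eqwhit} and Lemma \ref{lemcyl}(b),
\begin{equation}\label{eqclose}
\dist(\wt A(p),F')\lesssim\ve\,\ell(p),\qquad|y-\wt A(\Pi y)|\lesssim\ve\,\ell(\Pi y),
\end{equation}
for $p\in B_n(0,7)$ and $y\in F'\cap Q(0,7)$.

Let $I$ be the set of indices $i$ such that $B_i$ meets $B_n(0,5)$. For $i\in I$ put
$$\lambda_i=(\vphi_i\circ\Pi)\,(\mu'-\nu).$$
Then $\mu'-\nu=\sum_{i\in I}\lambda_i$ in $Q(0,5)$, and $\sum_{i\in I}\ell_i^n\lesssim1$. By \eqref{eqclose}, $\lambda_i$ is supported in $\wt B_i:=B(\wt A(p_i),3\ell_i)$. From Lemma \ref{lemcyl}(a) and \eqref{eqwhit},
\begin{equation}\label{eqlambda}
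\Bigl|\int f\,d\lambda_i\Bigr|\lesssim\ve\,\ell_i^n\Bigl(\sup_{\wt B_i}|f|+\ell_i\Lip(f_{|\wt B_i})\Bigr).
\end{equation}

\section{The stopping set is small}\label{secstop}

We will bound the $L^2$ norm of
$$W=|\rho-1|+|\nabla A|$$
in two ways. The existence of principal values and Lemma \ref{lemfourier} give $\int W^2\lesssim\tau^4+o(1)$. On the other hand, $W$ has size $\tau$ on average near each stopped point. So the stopped points have measure at most $C\tau^2+o(1)$.

\subsection{The upper bound}

\begin{lemma}\label{lemupper}
We have $\int_{B_n(0,2)}W^2\,dp\lesssim\tau^4+o(1)$.
\end{lemma}

\begin{proof}
Since $\YY_N\subset\overline\VV$, there is a kernel $K$, independent of $j$ and homogeneous of degree $-n$, whose components restrict to elements of $\VV$ and which satisfies $\|K-K^N\|\leq\alpha^2$. It is odd, and
\begin{equation}\label{eqgrad}
|\nabla K_{a,1}(z)|\lesssim(a+|z|)^{-n-1},\qquad0<a\leq1.
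\end{equation}

We check the hypotheses of Lemma \ref{lemfourier}. By \eqref{eqnear} and \eqref{eqclose}, $A\to0$ uniformly on $B_n(0,5)$. By \eqref{eqlambda}, $\mu'-\nu\to0$ weakly in $Q(0,5)$, and so the bounded functions $\rho$ tend weakly to $1$ on $B_n(0,5)$. This is (a). Condition (b) follows from \eqref{eqwhit}. It remains to prove (c).

For a measure $\lambda$ and $p\in B_n(0,3)$, write $T\lambda(p)=K_{\ell(p),1}*\lambda(\wt A(p))$. By \eqref{eqclose} there is $y\in F$ with $|y-\wt A(p)|\lesssim\ve\ell(p)$. Then (i), (ii) and \eqref{eqgrad} give
\begin{equation}\label{eqTmu}
|T\mu(p)|\leq|K_{\ell(p),1}*\mu(y)|+CM\ve=o(1).
\end{equation}

The value $T\lambda(p)$ depends only on the restriction of $\lambda$ to $B(0,5)$. Put $m_i=\lambda_i(\R^d)$, so that $|m_i|\lesssim\ve\ell_i^n$ by \eqref{eqlambda}. We write
$$T\mu-T\nu=T\lambda'+\sum_{i\in I}T\lambda_i',$$
where, with $\delta_z$ the unit mass at $z$,
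$$\lambda'=\mu_{|B(0,5)\setminus F}+\sum_{i\in I}m_i\delta_{\wt A(p_i)},\qquad\lambda_i'=\lambda_i-m_i\delta_{\wt A(p_i)}.$$
We have $\|\lambda'\|=o(1)$. By the weak type inequality of Theorem A on the graph of $A$, $T\lambda'\to0$ in measure.

Since $\ell$ is $\frac1{10}$-Lipschitz, for $y\in\wt B_i$ we have $\ell(p)+|\wt A(p)-y|\geq\ell(\Pi y)\geq\ell_i/2$, and hence
$$\ell(p)+|\wt A(p)-y|\gtrsim\ell_i+|p-p_i|.$$
Apply \eqref{eqlambda} to $f(y)=K_{\ell(p),1}(\wt A(p)-y)-K_{\ell(p),1}(\wt A(p)-\wt A(p_i))$. By \eqref{eqgrad},
$$|T\lambda_i'(p)|\lesssim\frac{\ve\,\ell_i^{n+1}}{(\ell_i+|p-p_i|)^{n+1}}.$$
Thus $\sum_i\|T\lambda_i'\|_{L^1(B_n(0,3))}\lesssim\ve\sum_i\ell_i^n=o(1)$. Together with \eqref{eqTmu}, this shows that $T\nu\to0$ in measure, which is (c).
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lemlower}
Let $x\in S\cap B(0,1)$ with $h=h(x)\geq\delta$, and let $p=\Pi x$. Then
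$$\int_{B_n(p,h)}W^2\,dq\gtrsim\tau^2h^n\qquad\mbox{and}\qquad\mu'(Q(p,5h))\lesssim h^n.$$
\end{lemma}

\begin{proof}
On $B:=B_n(p,h)$ we have $\ell\leq2h$. So the second inequality follows from Lemma \ref{lemcyl}(a) with $r=10h$.

The balls $B_i$ that meet $B$ have $\ell_i\leq3h$ and lie in $B_n(p,7h)$. Summing \eqref{eqlambda} over them, and using (iii) for the part of $\mu$ outside $F$, we get $\dd(\mu_{x,h},\nu_{x,h})=o(1)$. Since $\dd(\mu_{x,h},\sigma)\geq\tau$, for large $j$ we have
$$\frac\tau2\leq\dd(\nu_{x,h},\sigma)\lesssim\frac1{h^n}\int_B\Bigl(|\rho(q)-1|+\frac{|A(q)-x^\bot|}h\Bigr)\,dq.$$
By \eqref{eqclose}, $|A(p)-x^\bot|\lesssim\ve h$. Morrey's inequality gives
$$\sup_B|A-A(p)|\lesssim h\Bigl(\frac1{h^n}\int_B|\nabla A|^{n+1}dq\Bigr)^{1/(n+1)}.$$
Therefore $\tau^{n+1}h^n\lesssim\int_BW^{n+1}dq$. Since $W\leq\alpha=2C_1\tau$, the first inequality follows.
\end{proof}

\subsection{End of the proof of the Main Lemma}
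Let
$$S_1=\{x\in S\cap B(0,1):h(x)\geq\delta\}.$$
By the $5r$-covering theorem there are points $x_k\in S_1$ such that the balls $B_n(\Pi x_k,h(x_k))$ are disjoint and their fivefold dilates cover $\Pi(S_1)$. These balls lie in $B_n(0,2)$. Since $S_1\subset F'$, Lemmas \ref{lemlower} and \ref{lemupper} yield
$$\mu(S_1)\lesssim\sum_kh(x_k)^n\lesssim\tau^{-2}\int_{B_n(0,2)}W^2\,dp\lesssim\tau^2+o(1).$$
Now $\mu(S\cap B(0,1))\to\sigma(B(0,1))$. By the choice of $\delta$,
$$\mu\{x\in S\cap B(0,1):h(x)=0\}\geq\sigma(B(0,1))-C\tau^2-o(1),$$
where $C$ depends only on $d,n,N$. Fix $\tau$ so small that $C\tau^2\leq\frac12\sigma(B(0,1))$. Then for large $j$ the set on the left has positive measure. It is contained in $G$, and by \eqref{eqcone} it lies on a Lipschitz graph. This proves Main Lemma \ref{mlem}, and with it Theorem \ref{teo2}. \qed

\end{document}
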